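\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bM}{\mathbf M}
\newcommand{\Rec}{\mathrm{Rec}}
\newcommand{\eps}{\varepsilon}

\title{The self-organized critical state of Activated Random Walks in dimension~1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Activated Random Walks on a segment of $\Z$, with particles added one at a time and killed at the boundary. For every finite sleep rate, we prove that the stationary distribution converges, as the segment grows to $\Z$, to a translation-invariant and ergodic probability measure of critical density. This is the one-dimensional case of two conjectures of Levine and Silvestri.

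We also prove that a particle added to this critical state triggers an almost surely finite avalanche, whose extent has infinite mean, and that the state is invariant under this operation.
\end{abstract}

\noindent\emph{Keywords and phrases.} Activated random walks, self-organized criticality, infinite-volume limit, avalanches.

\noindent MSC 2020 \emph{subject classifications.} 60K35, 82C22, 82C27.

\section{Introduction}

After recalling the model and what is known about its stationary distribution, we state the results in Subsection~\ref{sec:results}. The proofs are outlined in Section~\ref{sec:sketch}.

\subsection{Presentation of the model}

Fix a sleep rate $\lambda\in(0,\infty)$. Each particle is either active or asleep. Active particles perform independent simple symmetric random walks on $\Z$, with jump rate $1$. An active particle which is alone on its site falls asleep at rate $\lambda$, and stays there until another particle arrives and wakes it.

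The \emph{driven-dissipative chain} on a finite set $V\subset\Z$ acts on configurations $S\in\{0,1\}^V$ of sleeping particles. In one step, an active particle is added and the system runs until no active particle remains, the particles which leave $V$ being killed. This evolution is called an \emph{avalanche}. The chain has a unique stationary distribution $\pi_V$, which does not depend on where the particles are added~\cite{LL}. If $V$ is not connected, $\pi_V$ is the product over its components.

\subsection{The critical density and the critical state}

On the whole line, the model started from an ergodic active configuration fixates below a critical density $\zeta_c$ and stays active above it~\cite{RSZ}. Self-organized criticality~\cite{BTW} predicts that the driven-dissipative chain finds this critical point by itself. A first link valid up to $\zeta_c$ was obtained by Forien~\cite{F24}, who showed that a segment loses a positive fraction of its particles exactly when the initial density exceeds $\zeta_c$. The prediction was then confirmed at the level of densities.

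\begin{theorem}[\cite{HJJ,F25,HRR}]\label{thm:known}
The mean density of $\pi_{[1,n]}$ tends to $\zeta_c$ as $n\to\infty$, and $\zeta_c<1$.
\end{theorem}

The prediction, however, concerns a critical \emph{state}, and not only a number. Levine and Silvestri conjectured that $\pi_V$ has a limit as $V\uparrow\Z^d$, and that the origin is occupied in this limit with probability equal to the stationary density \cite[Conjectures 13 and 15]{LS}.

Two works come closest to this question. Johnson, Junge and Meisel~\cite{JJM} show that under $\pi_{[1,n]}$ the density is close to $\zeta_c$ on all subintervals down to logarithmic length. They also improve a lower bound on the tail of avalanches from~\cite{HJJM}. Hoffman, Richey and Son~\cite{HRS} prove that the one-site marginal converges in the related point-source model. To our knowledge, no marginal of $\pi_V$ in the bulk was known to converge, and avalanches were not known to be tight.

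For the Abelian sandpile in dimension $d\ge2$, the infinite-volume limit exists~\cite{AJ} and avalanches are finite~\cite{JR,BR}. The proofs go through a bijection with spanning trees, which has no known analogue here.

\subsection{Main results}\label{sec:results}

\begin{theorem}\label{thm:limit}
For every $\lambda\in(0,\infty)$ there is a translation-invariant and ergodic probability measure $\pi$ on $\{0,1\}^\Z$ such that $\pi_{V_n}\to\pi$ weakly, for every increasing sequence of finite sets $V_n$ with union $\Z$. Moreover, $\pi(S(0)=1)=\zeta_c$.
\end{theorem}

The dynamics also passes to the limit. The \emph{extent} of an avalanche is the largest distance between its starting point and a site that it visits.

\begin{theorem}\label{thm:aval}
Let $\lambda\in(0,\infty)$, and add an active particle at the origin of a configuration with law $\pi$. The resulting avalanche is almost surely finite, and the final configuration has law $\pi$. The avalanches started at the origin under $\pi_{V_n}$ converge in law to this avalanche. Its extent is at least $m$ with probability at least $1/m$.
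\end{theorem}

The last bound is inherited from the same bound in finite volume, for an avalanche started at the centre of a segment of length at least $2m$ \cite[Theorem 3]{HJJM}. The new statement is finiteness. It fails for $\lambda=\infty$, where every added particle leaves the segment.

\subsection{Some perspectives}

We do not prove that $\pi$ is also the local limit of the point-source model, or of the conservative model as the density increases to $\zeta_c$ \cite[Question 14]{LS}. Our argument uses the exact invariance of $\pi_V$ under additions of particles, which these models lack. We obtain no rate of convergence and no explicit upper bound on the tail of avalanches, for which a power law is conjectured in~\cite{JJM}. Finally, the proofs are specific to dimension one.

\section{Sketches of the proofs}\label{sec:sketch}

We view the odometer as an interface, the lowest \emph{stable path} in the medium formed by the instructions (see~\cite{BT} for such models). Its slope is the flux of particles. A stable path may turn downwards freely, whereas turning upwards requires sleep instructions. Adding particles shears the medium without changing its law. The construction of paths from left to right, and its superadditivity, come from the layer percolation of~\cite{HJJ}.

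The difficulty is that the piece of interface seen in a window is selected by the whole segment, and that this selection could favour different patterns at different sizes. The same difficulty arises for the environment seen from a geodesic~\cite{Bates,MSZ}.

\subsection{Forcing the interface}

We resample part of the medium near the interface and add particles at four sites. At each of them we plant an \emph{anchor}, a rare structure which holds the interface against the added particles. With probability bounded below, the interface then follows, between the anchors, a path which does not depend on the rest of the segment. Since this can be done at arbitrarily large scales, the ergodic theorem forces all the limit states to have the statistics of that path (Section~\ref{sec:resample}). This is a macroscopic version of the modification argument of van den Berg and Kesten~\cite{BK}.

To compute the cost of the modification, we describe $\pi_V$ by a recurrence condition on two-sided stacks (Section~\ref{sec:stacks}). This description is inspired by the recurrent states of sandpiles and abelian networks~\cite{Dhar,BL}.

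\subsection{Working at an unknown scale}

The anchors must beat the true fluctuations, whose order is not known. We therefore define a scale of slopes $s(\ell)$ through a crossing probability, and show that the stationary path has bounded entropy at this resolution (Section~\ref{sec:coarse}). We then prove that $s(\ell)\to\infty$, by playing rigidity against the insertion of particles, in the spirit of~\cite{GP}.

Next we show that the path does fluctuate at this scale (Section~\ref{sec:shape}). Adding up fluctuations over many scales gives upward turns large enough to pay for the concatenation of independent pieces, and this produces the anchors (Section~\ref{sec:anchors}).

\subsection{Obtaining Theorems~\ref{thm:limit} and~\ref{thm:aval}}

These steps identify the limit after averaging over a window longer than the logarithm of the distance to the boundary. As in~\cite{HRS}, we remove the averaging by proving an approximate invariance under translations, here by moving the boundary (Section~\ref{sec:pointwise}). The same resampling gives the finiteness of avalanches (Section~\ref{sec:finite}).

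\section{A two-sided site-wise representation}\label{sec:stacks}

Intervals are intervals of $\Z$. The letters $c$ and $C$ denote positive constants which may change from line to line.

\subsection{Stable paths}

The \emph{stack} at a site $x$ consists of arrows and marks indexed by $k\in\Z$. Arrow number $k$ points left or right, and separates the positions $k-1$ and $k$. The mark $\sigma_x(k)\in\{0,1\}$ is attached to position $k$. Under $\bP$ all these entries are independent, the arrows are uniform, and the marks equal $1$ with probability $p=\lambda/(1+\lambda)$. For $k\ge0$ this is the usual array of instructions~\cite{Rolla}: the mark tells whether a sleep instruction occurs between jumps $k$ and $k+1$.

Let $L_x(k)$ and $R_x(k)$ be the signed numbers of left and right arrows between the positions $0$ and $k$, so that $L_x(k)+R_x(k)=k$. A \emph{state} on an interval $V$ is a pair $\omega=(S,\tau)$, where $S\in\Z^V$ and $\tau$ is a family of stacks. For a \emph{path} $u:V\to\Z$, put
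\[
S_u(x)=S(x)+R_{x-1}(u(x-1))+L_{x+1}(u(x+1))-u(x),
\]
with $u=0$ outside $V$. The path is \emph{stable at $x$} if $S_u(x)\le\sigma_x(u(x))$. A path on $[a,b]$ is \emph{stable} if it is stable at the interior sites. For paths on the whole of $V$, we regard the two neighbours of $V$ as the ends.

Stability at $x$ is preserved when the path is lowered at the neighbours of $x$. Hence the minimum of two stable paths is stable. More generally, we have the following \emph{gluing rule}. Let $P$ and $P'$ be stable on $[a,c]$ and $[b,d]$, with $a<b<c<d$. If $P(b)\le P'(b)$ and $P'(c)\le P(c)$, then their minimum is stable on $[a,d]$.

By the law of large numbers, $S_u$ equals half the discrete Laplacian of $u$, up to $O(1)+o(\|u\|_\infty)$. So there are stable paths with any given ends, and those lying under a given one are bounded below. Thus there is a lowest stable path with given ends, which we call \emph{minimal}. We use the following properties constantly.
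\begin{itemize}
\item A minimal path has $S_u\in\{0,1\}$, and its restrictions are minimal.
\item A stable path which is at or above a minimal path at two sites is at or above it in between.
\item The event that a given path is minimal does not involve the entries above it. These entries are therefore \emph{fresh}: conditionally on the path and on the other entries, they have their original law.
\end{itemize}

\subsection{Recurrent states}

Let $\bM$ be the product of the counting measure on $\Z^V$ and of $\bP$. Let $T_u\omega$ be the state made of $S_u$ and of the stacks shifted by $u$. The maps $T_u$ form an almost everywhere free action of $\Z^V$ which preserves $\bM$.

A state is \emph{recurrent} if the zero path is minimal on $V$. The set $\Rec_V$ of these states contains exactly one point of almost every orbit. Let $Q_V$ be the normalized restriction of $\bM$ to $\Rec_V$, and write $Q_m=Q_{[1,m]}$.

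\begin{lemma}\label{lem:Q}
\begin{enumerate}[(a)]
\item We have $\bM(\Rec_V)=(|V|+1)2^{-|V|}$.
\item For $\chi\in\Z^V$, adding $\chi$ to $S$ and passing to the recurrent state of the orbit is a bijection which preserves $Q_V$.
\item Under $Q_V$, the entries above $0$ are fresh and $S$ has law $\pi_V$.
\item If $V$ is a disjoint union of intervals $I_j$, then
\[
Q_V\le\frac{\prod_j(|I_j|+1)}{|V|+1}\ \bigotimes_jQ_{I_j}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If two sets contain one point of each orbit, the natural bijection between them is piecewise of the form $T_u$, so it preserves $\bM$. Applied to $\Rec_V$ and $\Rec_V+\chi$, this gives (b).

For (a), compare with the set obtained when stability is defined by $S_u\le0$. It consists of the states with $S\equiv0$ in which no non-zero path $u\le0$ has $S_u\le0$. If the arrows number $0$ of two neighbours point at each other, undoing them gives such a path. Conversely, undoing jumps cannot decrease the total mass, so such a path has $S_u\equiv0$ and undoes no jump out of its support. Following the arrows number $0$ inside this support, we find two which point at each other. Exactly $|V|+1$ choices of the arrows number $0$ avoid this.

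Recurrence involves neither the entries above $0$ nor the marks $\sigma_x(0)$ at empty sites. By the least action principle~\cite{Rolla}, the minimal path after adding $\delta_x$ counts the jumps of the avalanche started at $x$. So (c) follows from (b). Finally, (d) follows from (a), since restrictions of recurrent states are recurrent.
\end{proof}

Part (d) plays the role of the union bound over boundary fluxes in~\cite{JJM}. The zero path of a recurrent state is denoted by $\Gamma$.

\subsection{Limit states}

Let $J_k\subset V_k$ be intervals such that $|J_k|/\log(2+d_k)\to\infty$, where $d_k$ is the distance from $J_k$ to $\Z\setminus V_k$. Let $\bar Q_k$ be the law, under $Q_{V_k}$, of the state seen from a uniform site of $J_k$.

Let $E$ be an event depending on $m$ consecutive sites. Cut $J_k$ into $K$ blocks of length $m$, and let $X$ be the number of blocks on which $E$ occurs. By Lemma~\ref{lem:Q}(d), the mean of $Q_m(E)^{-X}$ is at most $(d_k+2m)(2m+2)^K$. Jensen's inequality gives
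\begin{equation}\label{eq:limit}
\limsup_k\bar Q_k(E)\le\frac{\log(2m+2)}{\log(1/Q_m(E))}.
\end{equation}
The bound is uniform in $E$, so the densities of the marginals of $\bar Q_k$ with respect to $Q_m$ are uniformly integrable. Hence, along a subsequence, $\bar Q_k(E)\to\mu(E)$ for every event $E$ depending on the state at finitely many sites. We call $\mu$ a \emph{limit state}. It is translation-invariant.

\subsection{Guides}

The \emph{height} of position $k$ at $x$ is $L_x(k)$, and the lowest position of a given height is a \emph{corner}. The \emph{flux} of a path is
\[
g_u(x)=L_{x+1}(u(x+1))-R_x(u(x))+\textstyle\sum_{z\le x}S(z).
\]
It is defined up to a constant common to all the paths, and $S_u(x)=g_u(x)-g_u(x-1)$.

A \emph{guide} is a path made of corners. It is built from left to right, given its starting corner and its flux. A path which starts at or above a guide, with a flux at least as large, stays at or above it. A path which starts strictly below, with a strictly smaller flux, stays strictly below. The \emph{view} from a guide is the family of stacks shifted by this guide.

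Let $\PP$ be $\bP$ conditioned on all the arrows number $0$ pointing left, with expectation $\E$. Under $\PP$, the pieces between consecutive corners are i.i.d., and each contains a geometric number of right arrows, with mean $1$. This has two consequences.

First, if a corner is chosen at each site as a function of the stacks on its left, then the view from these corners has law $\PP$. Second, the height difference between two guides with prescribed fluxes, minus the sum of their flux differences, is a martingale. If we stop it when the height difference exceeds $w$, then for $t\le w$,
\begin{equation}\label{eq:mart}
\PP(\text{it moves by }t\text{ within }n\text{ steps})\le2\exp\big(-ct^2/(nw)\big).
\end{equation}
The same holds for a guide running in the fresh entries above any path.

\begin{lemma}\label{lem:count}
Take $S\equiv0$. For $E\subset\Rec_{[1,m]}$, let $E'$ be the event that some path $u$ on $[0,m+1]$, with $u(0)=0$ and $g_u(0)=0$, is such that the restriction of $T_u\omega$ to $[1,m]$ belongs to $E$. Then $Q_m(E)\le Cm^2\,\PP(E')^{1/2}$.
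\end{lemma}

\begin{proof}
Count the restrictions to $[1,m]$ of these paths. Given $S_u$, the height at each site is imposed by what precedes, and any position with this height may be chosen. Summing over these positions turns $\PP$ into $2\bP$. So the mean count is $2^m\bM(E)\ge Q_m(E)$. By minimality there is at most one path for each height at $m+1$, so by~\eqref{eq:mart} the second moment of the count is at most $Cm^4$. We conclude with the Cauchy--Schwarz inequality.
\end{proof}

\section{Coarse-graining the stationary path}\label{sec:coarse}

\subsection{Preliminary: a polynomial bound}

Take $S\equiv0$ and stacks with law $\PP$. Let $Y_m\in[0,m]$ be the largest value of $g_u(m)$ over the stable paths on $[0,m+1]$ with $u(0)=0$ and $g_u(0)\le0$.

The \emph{input} of a path at $x$ is the pair $\big(R_{x-1}(u(x-1)),g_u(x-1)\big)$. From any given input, the largest increase of the flux over $m$ sites, an initial decrease being allowed, has the law of $Y_m$. Hence $\E Y_m$ is superadditive, and we set $\rho=\sup_m\E Y_m/m=\lim_m\E Y_m/m$. The next lemma adapts the martingale method of~\cite{Kesten}.

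\begin{lemma}\label{lem:poly}
For large $m$, we have $\PP(|Y_m-\E Y_m|>m^{0.9})\le\exp(-m^c)$. If $m$ is a power of $2$, then $\E Y_m\ge\rho m-Cm^{0.9}$.
\end{lemma}

\begin{proof}
Let $b=\lceil m^{0.7}\rceil$, and cut $[1,m]$ into blocks with lengths in $[b,2b]$. A block of length $n$ is \emph{tame} if each guide with input $(i,g)$ and constant flux, where $|i|\le3m^2$ and $|g|\le2m$, leaves the block at a height within $b^2$ of $i+gn$. By~\eqref{eq:mart}, this fails with probability at most $\exp(-m^c)$.

Reveal the blocks from left to right. Assume that the previous ones are tame, and let $\beta,\beta'$ be two tame values of the next one. Let $A$ be a large constant. Couple the later stacks so that those following $\beta$ coincide with those following $\beta'$, viewed from the guide with initial height $-Ab^2$ and constant flux $-2Ab$.

Take an optimal path for $\beta$. We may choose it minimal, so its flux lies in $[-m,m]$ and varies by at most $2b$ in the block. It has an input $(i,g)$ with $|i|\le3m^2$, and leaves the block at height $i+gn+O(b^2)$. In $\beta'$, take the minimal path with the same $i$ and with exit height lowered by $Ab^2$. By comparison with guides, its flux is $g-Ab^2/n+O(b)$. For large $A$, this lies between $g+2b-2Ab$ and $g$. Hence both junctions with the remaining parts of the optimal path are stable, and the final flux is lowered by at most $2Ab$.

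The increments of the Doob martingale of $Y_m$ are thus at most $Cb$ as long as the blocks are tame. Since $\sqrt{mb}\le 2m^{0.85}$, Azuma's inequality gives the first claim. A union bound over the inputs at the midpoint then gives $\E Y_{2m}\le2\E Y_m+Cm^{0.9}$. Iterating this gives the second claim.
\end{proof}

By another union bound, outside an event of probability $\exp(-m^c)$, every stable path on $[0,m+1]$ with $u(0)=0$ and $|g_u|\le m$ satisfies
\begin{equation}\label{eq:gain}
g_u(x')-g_u(x)\le\rho(x'-x)+m^{0.9}\qquad(x<x').
\end{equation}

\subsection{Lines and the scale of slopes}

A \emph{line} with slope $\gamma$ is a guide with flux $\lfloor\rho x+\gamma\rfloor$, where $\rho x+\gamma$ is an integer at its starting site. Heights and slopes are always measured from a reference line. Rounding changes a flux by at most $1$, which will be negligible or absorbed in the constants.

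A \emph{strip} of thickness $w$ is the region between two lines with the same slope which start $w$ apart. A \emph{scale} is a power of $2$. For a scale $\ell$, let $s(\ell)$ be the smallest $s\in\{1,2,4,\dots\}$ such that, with $\PP$-probability at least $1/2$, a strip of thickness $\ell s$ over $[0,4\ell]$ contains a stable path. Put $h(\ell)=\ell s(\ell)$. This function is non-decreasing. We write $s$ and $h$ when the scale is clear.

By Lemma~\ref{lem:poly} and~\eqref{eq:gain}, with high probability an optimal path for $Y_{4\ell}$ has flux $\rho x+O(\ell^{0.9})$. Comparing it with two lines, we get
\begin{equation}\label{eq:spoly}
s(\ell)\le C\ell^{0.9}.
\end{equation}
Strips piled on top of each other are i.i.d. Together with~\eqref{eq:mart}, this gives
\begin{equation}\label{eq:cross}
\PP(\text{no stable path on }[0,4\ell]\text{ stays within }yh\text{ of a given line})\le Ce^{-cy}.
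\end{equation}
The same holds with the line replaced by an affine function bounded by $100yh$.

\subsection{The entropy bound}

In a recurrent state, the \emph{frame} $\Lambda_x$ at scale $\ell$ is a random line starting at $x$. Its starting corner is uniform among the $h$ highest corners at or below $\Gamma(x)$. Its slope is uniform among the $s$ largest slopes for which the line is at or below $\Gamma$ at $x+\ell$. These choices are independent for different sites.

The \emph{gap} $G_x$ is the height of $\Gamma$ above $\Lambda_x$ at $x+\ell$. The \emph{turn} $\Delta_x$ is the slope of $\Lambda_{x+\ell}$ minus that of $\Lambda_x$.

\begin{lemma}\label{lem:entropy}
There are $c,C>0$ such that the following holds. Let $\ell$ be a scale, let $B\ge2$ be an integer, and let $\Psi\ge0$ be a function of the stacks on $[0,B\ell]$. Let $\Psi_x$ be its value on the view from $\Lambda_x$. If $m\ge\ell^{20}$ and $m$ is large in terms of $B$, then with $Q_m$-probability at least $1-\exp(-m^c)$,
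\[
\sum_{x\le m-B\ell}\Big(\frac{|\Delta_x|}s+\frac{G_x}h\Big)\le Cm
\qquad\text{and}\qquad
\sum_{x\le m-B\ell}\Psi_x\le CB\big(1+\log\E e^\Psi\big)m.
\]
\end{lemma}

\begin{proof}
It is enough to treat each residue class modulo $\ell$. By Lemma~\ref{lem:Q}(d), we may assume that it is $x_i=1+i\ell$, with $0\le i\le K$ and $K\approx m/\ell$. By Lemma~\ref{lem:count}, we may work under $\PP$ and bound the probability that some minimal path $\Gamma$, with zero input, violates the bounds.

The frames $\Lambda_{x_i}$ can be generated as follows. Relative to $\Lambda_{x_{i-1}}$, the frame $\Lambda_{x_i}$ starts with height $a_ih+U_i$ and flux $b_is+U_i'$. Here $U_i\in[0,h)$ and $U_i'\in[0,s)$ are independent uniform integers, and the integers $a_i\ge-1$ and $b_i$ are then determined by $\Gamma$. The first frame is located relative to height and flux $0$. We fix the $U_i$ and $U'_i$.

In the view from $\Lambda_{x_i}$, use the units $\ell$ and $h$. Let $Z_i$ be the least $y\ge2$ such that:
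\begin{enumerate}[(1)]
\item the line from $(0,0)$ with slope $s$ has height at most $y$ at abscissa $1$;
\item the line from $(1,y)$ with slope $-98ys$ has height at most $-90y$ at abscissa $2$;
\item some stable path on $[0,2]$ stays within $y$ of $t\mapsto2y-10yt$;
\item the line from $(0,1)$ with slope $-10ys$ has negative height at abscissa $1$.
\end{enumerate}
For a view with law $\PP$, this variable has an exponential tail, uniformly in $\ell$, by~\eqref{eq:mart} and~\eqref{eq:cross}.

Increasing the slope of a frame by $s$ makes it end above $\Gamma$. So (1) gives $G_{x_i}\le Z_ih$ and $a_{i+1}\le Z_i$. If $b_{i+1}\le-100Z_i$, then by (2) the height of $\Gamma$ at abscissa $2$ is at most $-90Z_i$. The path in (3) is then above $\Gamma$ at $0$ and at $2$, and below it at $1$, which contradicts minimality. Hence $b_{i+1}>-100Z_i$.

The flux of $\Gamma$ varies by at most $\ell$ on a block. So the flux of $\Lambda_{x_i}$ is at least that of $\Gamma$ minus $\ell+2s$, and by (4) it is at most that of $\Gamma$ plus $\ell+CZ_is$. With~\eqref{eq:gain}, this gives $\sum b_i\le C(K+Z_K)$. Altogether,
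\[
\sum_i(|a_i|+|b_i|)\le C\sum_iZ_i.
\]

Now fix a sequence $(a_i,b_i)$. Each corresponding line starts at a corner determined by the stacks on its left. So the $Z_i$ in a residue class modulo $3$ are i.i.d., and $\PP(\sum Z_i\ge tK)\le e^{(C-ct)K}$. At most $(Ct)^{3K}$ sequences are compatible with $\sum Z_i<(t+1)K$. Summing over large integers $t$, we see that, outside an event of probability $e^{-K}$, every path under consideration has $\sum Z_i\le CK$. This proves the first bound and leaves only $e^{CK}$ sequences.

For each of these sequences, the $\Psi_{x_i}$ in a residue class modulo $B+1$ are i.i.d. The second bound follows from the exponential Markov inequality.
\end{proof}

A \emph{sample of length $m$} is the law of the state seen from a uniform site of $[1,m]$, under a probability measure at most $m^3Q_m$ for which the entries above $0$ are fresh. A \emph{bulk sequence} is a sequence $(\mu_k,\ell_k)$, with scales $\ell_k\to\infty$, in which each $\mu_k$ is a limit state or a sample of length at least $\ell_k^{100}$. Samples are only needed in Section~\ref{sec:pointwise}.

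By Lemma~\ref{lem:entropy} and~\eqref{eq:limit}, the following holds along a bulk sequence, at the scale $t\ell_k$, for any fixed $t\in2^\Z$. After discarding an event of probability $o(1)$,
\begin{equation}\label{eq:means}
\mu_k\big[|\Delta_0|/s+G_0/h\big]\le C,\qquad\mu_k[\Psi_0]\le CB\big(1+\log\E e^\Psi\big).
\end{equation}
In particular, for an event $E$ depending on the stacks on $B$ blocks,
\begin{equation}\label{eq:transfer}
\mu_k(\text{the view from }\Lambda_0\text{ is in }E)\le\frac{CB}{\log(1/\PP(E))}+o(1).
\end{equation}

\subsection{The scale of slopes diverges}

\begin{lemma}\label{lem:diverge}
We have $s(\ell)\to\infty$ as $\ell\to\infty$.
\end{lemma}

\begin{proof}
Let $\mu$ be a limit state obtained with $J_k=V_k$, and let $\mathcal I$ be the $\sigma$-field of translation-invariant events. Fix $\ell$. Lemma~\ref{lem:entropy}, the bound~\eqref{eq:limit} and the Borel--Cantelli lemma show that the conclusion of Lemma~\ref{lem:entropy} holds $\mu$-almost surely for all large scales $m$. By the ergodic theorem, $\mu\big[|\Delta_0+\Delta_\ell|\bigm|\mathcal I\big]\le C_1s(\ell)$, with $C_1$ independent of $\ell$.

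Assume that $s(\ell)\le s_0$ for infinitely many $\ell$, and fix an integer $j>20C_1s_0$. Let $\psi_\ell$ be the probability, given the state, that the slopes of $\Lambda_x$ and $\Lambda_{x+2\ell}$ differ by at least $j/2$, for $x$ uniform in $(-2\ell,-\ell]$. If a probability measure $\nu$ has a bounded density with respect to $\mu$, the ergodic theorem applied to this density gives
\[
\limsup\nu[\psi_\ell]\le1/10
\]
along these scales.

By Theorem~\ref{thm:known}, empty sites have positive density under $\mu$. So there are $j$ sites which are all empty with positive probability. Let $\nu$ be $\mu$ conditioned on this event, and let $\nu'$ be its image when we set $S(x)=\sigma_x(0)=1$ at these sites. In finite volume this operation preserves recurrence, and the image of the restricted measure is at most $p^{-j}Q_V$. So $\nu$ and $\nu'$ both have bounded densities.

When the $j$ sites lie between $x+\ell$ and $x+2\ell$, the operation increases the difference of the two slopes by exactly $j$. Hence $\nu[\psi_\ell]+\nu'[\psi_\ell]\ge1-o(1)$, a contradiction.
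\end{proof}

From now on we let $\ell\to\infty$, all the other parameters being fixed. By Lemma~\ref{lem:diverge} and~\eqref{eq:mart}, \emph{lines are straight} in the following sense. For fixed $B$, with $\PP$-probability tending to $1$, all the lines starting at a given site with height and slope bounded by $Bh$ and $Bs$ stay within $o(h)$ of the corresponding affine functions over $B\ell$ sites. By monotonicity, it is enough to check this on a finite net. By~\eqref{eq:transfer}, the same holds along bulk sequences. We therefore identify such lines with affine functions.

\section{The stationary path is not straight}\label{sec:shape}

\subsection{Deep valleys are rare}

We start with an observation. Suppose that a minimal path is within $w$ of height $0$ at the sites $0,r,2r,3r$. Suppose also that there are stable paths on $[0,3r]$ within $w$ of the constant $2w$, and within $w$ of the affine function equal to $-3w$ at $2r$ and to $2w$ at $3r$. Then
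\begin{equation}\label{eq:modulus}
\text{the minimal path is within }15w\text{ of height }0\text{ on }[0,r].
\end{equation}
Indeed, the first stable path is an upper bound. If the minimal path were below $-14w$ at some $x\le r$, the second one would be above it at $x$ and at $3r$, and below it at $2r$.

A \emph{valley of depth $w$} under a line is a stable path, on some subinterval, which has both ends at or above the line and goes $w$ below it. Put $s^\sharp(\ell)=\sup_{r\ge\ell}s(r)\ell/r$.

\begin{lemma}\label{lem:valley}
For all $\eps>0$ and $B\ge1$ there is $M$ with the following properties.
\begin{enumerate}[(a)]
\item Along every bulk sequence, for large $k$, the path $\Gamma$ is within $Mh$ of $\Lambda_0$ on $[0,B\ell_k]$ with probability at least $1-\eps$.
\item For large $\ell$, a valley of depth $M\ell s^\sharp(\ell)$ under a given line on $[0,\ell]$ exists with $\PP$-probability at most $\eps$.
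\end{enumerate}
\end{lemma}

\begin{proof}
By~\eqref{eq:means}, the heights of $\Gamma$ at the first $B+4$ multiples of $\ell_k$ are tight in units of $h$. Then (a) follows from~\eqref{eq:modulus}, the two stable paths being provided by~\eqref{eq:cross} and~\eqref{eq:transfer}.

For (b), take a limit state and a large $K\in2^{\mathbb N}$, and put $w=K^2\ell s^\sharp(\ell)\ge h(K\ell)$. By (a) there is $M_0$, independent of $K$, such that with probability at least $3/4$ the path $\Gamma$ is within $M_0w$ of its frame at scale $K\ell$ on $[0,K\ell]$. On $K/2$ disjoint intervals of length $\ell$, consider lines parallel to this frame at height $2M_0w$. On this event, minimality forbids a valley of depth $4M_0w$ under any of them. If each such valley had $\PP$-probability more than $\eps$, the absence of all of them would have $\PP$-probability at most $(1-\eps)^{K/2}$. For large $K$, this contradicts~\eqref{eq:transfer}.
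\end{proof}

\subsection{Limit shapes}

A scale $\ell$ is \emph{$A$-regular} if, for every scale $r$,
\[
s(r)\le A\max\big\{(\ell/r)^{0.02},(r/\ell)^{0.92}\big\}\,s(\ell).
\]
The same bound then holds for $s^\sharp(r)$.

Consider a bulk sequence of $A$-regular scales. Along a subsequence, $s(t\ell_k)/s(\ell_k)$ has a limit $s^*(t)$ for each $t\in2^\Z$. Moreover, the heights of $\Gamma$ above $\Lambda_0$ at the sites $x\ell_k$, divided by $h(\ell_k)$, converge jointly in law for dyadic $x\ge0$. We call the limit $\varphi$ a \emph{limit shape}, and put $D_t(x)=(\varphi(x+t)-\varphi(x))/t$. Modulo affine functions, the law of $\varphi$ is invariant under translations. By~\eqref{eq:means},
\[
\mathrm E\,|D_t(t)-D_t(0)|\le Cs^*(t).
\]
The mean of $D_t(t)-D_t(0)$ is proportional to $t$, whereas $s^*(t)=o(t)$ at infinity. Therefore
\begin{equation}\label{eq:centred}
\mathrm E\,[D_t(t)-D_t(0)]=0.
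\end{equation}

\begin{lemma}\label{lem:rough}
For every $A$ there are $t,K\in2^\Z$, with $t\le1/16$, such that the following holds. For every limit shape along $A$-regular scales, the probability that $\varphi$ is within $10^{-3}$ of an affine function on $t\Z\cap[0,K]$ is at most $1/2$.
\end{lemma}

\begin{proof}
Given a line, let $E$ be the event that some minimal path on $[0,5\ell]$ is within $0.003h$ of it at all the multiples of $t\ell$. Apply~\eqref{eq:modulus} with $r=t\ell$ on each step of this grid. Since $h(t\ell)\le At^{0.98}h$, for small $t$ all the required stable paths exist with $\PP$-probability at least $0.9$, by~\eqref{eq:cross}. In that case, $E$ implies that a given strip of thickness $h/2$ over $[0,4\ell]$ contains a stable path. By the definition of $s(\ell)$, we get $\PP(E)\le0.7$ for large $\ell$.

Now use the frame at scale $K\ell$. With probability at least $3/4$, the path $\Gamma$ is within $CAK^2h$ of it on $[0,K\ell]$. If moreover $\Gamma$ is nearly affine in the above sense, then $E$ occurs on $\lfloor K/6\rfloor$ disjoint intervals along one of $CA^2K^4$ fixed affine functions. This has $\PP$-probability at most $CA^2K^4\,0.7^{\lfloor K/6\rfloor}$. For large $K$, we conclude with~\eqref{eq:transfer}.
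\end{proof}

\subsection{Nearby minimal paths meet}

Let $t_1$ be given by Lemma~\ref{lem:rough} for $A=2$. For a $2$-regular scale $\ell$, put $n=2t_1\ell$. The \emph{depth} of a path on $[0,n]$ is the average of its heights at $0$ and $n$ minus its height at $n/2$, divided by $h$. Under $\PP$, let $W$ be the minimal path on $[0,n]$ with both ends on a given line. By~\eqref{eq:cross} and Lemma~\ref{lem:valley}(b), its distance to this line is tight in units of $h$.

There is $c_1>0$ such that, along every bulk sequence of $2$-regular scales and for large $k$, both for $\Gamma$ and for $W$,
\begin{equation}\label{eq:signs}
\{\text{depth}\ge c_1\}\text{ and }\{\text{depth}\le-c_1\}\text{ each have probability at least }c_1.
\end{equation}
If this failed for $\Gamma$, a diagonal argument would give a limit shape for which $D_{t_1}(t_1)-D_{t_1}(0)$ has a constant sign. By~\eqref{eq:centred} it would vanish, contradicting Lemma~\ref{lem:rough}. To pass to $W$, compare $\Gamma$ with the minimal path whose ends are on a line passing just below, or just above, the ends of $\Gamma$. This line can be chosen in a fixed finite net, so~\eqref{eq:transfer} gives the claim with a smaller $c_1$.

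For a configuration $S$ on $[0,n]$, let $\theta(S)$ be the $\bP$-probability that some stable path $u>0$ on $[0,n]$ has height at most $c_1h/2$ at $n/2$. Call $S$ \emph{hard} if $\theta(S)\le1-c_1/2$.

\begin{lemma}\label{lem:hard}
Along a bulk sequence of $2$-regular scales, the configuration on $[0,n]$ is hard with probability at least $c_1-o(1)$. The same holds for the configuration $S_W$ under $\PP$.
\end{lemma}

\begin{proof}
The proof is the same in both cases, so we write it for $W$. Condition on $W$ and on the entries which are not above it. Assume that $W$ has depth at least $c_1$ and is within $Mh$ of the reference line, where $M$ is large.

In the fresh entries, consider the guide $W'$ with the same flux as $W$, starting $10Mh$ above it. By~\eqref{eq:mart}, it stays parallel to $W$ up to $o(h)$. Consider also the line $\Lambda'$ at height $2Mh$, and the line $\Lambda''$ which passes $c_1h/4$ below the two ends of $W+10Mh$.

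The entries above $W'$ are fresh, and $S_{W'}=S_W$. So with probability at least $\theta(S_W)-o(1)$, there is a stable path above $\Lambda'$, with its ends above $\Lambda''$ and its midpoint below $\Lambda''$. The entries above $\Lambda'$ are also fresh. Hence this probability is at most the $\PP$-probability that the minimal path with ends on a line has positive depth, up to $o(1)$. By~\eqref{eq:signs}, we get $\theta(S_W)\le1-c_1+o(1)$, where the errors tend to $0$ in probability. It remains to let $M\to\infty$.
\end{proof}

\begin{proposition}\label{prop:meet}
There are $\eta,c_2>0$ such that, for every large $2$-regular scale, the following holds under $\PP$. The minimal paths $W_-$ and $W_+$ on $[0,n]$, with ends on the parallel lines at heights $-2\eta h$ and $2\eta h$, have a common point with probability at least $c_2$.
\end{proposition}

\begin{proof}
The depths $d_\pm$ of these paths, each measured from its own line, are tight and have the same law. Since $W_-\le W_+$, we have $d_--d_++5\eta\ge0$ with high probability. Truncating the depths and using Markov's inequality, we find that for small $\eta$ the midpoints are within $c_1h/2$ of each other, except with probability $c_1^2/8$. Given $W_-$, the probability that this happens with no common point is at most $\theta(S_{W_-})$. By Lemma~\ref{lem:hard}, we can take $c_2=c_1^2/4$.
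\end{proof}

\section{Construction of the anchors}\label{sec:anchors}

This section proves the following statement. Its main feature is that $c_\delta$ does not depend on $\ell$.

\begin{proposition}\label{prop:anchor}
For every $\delta>0$ there are $c_\delta>0$ and arbitrarily large $2$-regular scales $\ell$ for which the following holds under $\PP$. Let $F=\lfloor s/\delta\rfloor$, and let $\Lambda$ be a line whose flux is increased by $F$ from the origin onwards. There are $a\le\delta\ell$ and an event $\mathcal A$, depending on the entries above $\Lambda$ on $[-a,a]$, with $\PP(\mathcal A)\ge c_\delta$. Given $\mathcal A$, with probability at least $1-\delta$ there is a stable path on $[-\ell,\ell]$ whose height above $\Lambda$ exceeds $F|x|$ everywhere and is at most $\delta h$ on $[-a-1,a+1]$.
\end{proposition}

Take a scale $r_0$ at which $s$ reaches a new maximum, and let $\ell$ maximize $s(r)r^{-0.91}$ over $r\ge r_0$. By~\eqref{eq:spoly} and Lemma~\ref{lem:diverge}, this gives scales $\ell_k\to\infty$ such that
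\begin{equation}\label{eq:unit}
s(r)\le\max\big\{1,(r/\ell_k)^{0.91}\big\}\,s(\ell_k)\quad\text{for all }r.
\end{equation}
Fix a limit state $\mu$, and pass to a subsequence which defines $s^*$ and a limit shape $\varphi$.

\subsection{Large upward turns}

\begin{lemma}\label{lem:turn}
For every $A$ there are $t\le1$ in $2^\Z$ and an integer $K$ such that $\mathrm E\,|D_t(Kt)-D_t(0)|>As^*(t)$.
\end{lemma}

\begin{proof}
Assume the contrary. For $t'\ge t$, the slope $D_{t'}$ is an average of slopes $D_t$, so $\mathrm E|D_{t'}(t')-D_{t'}(0)|\le As^*(t)$. If $\inf_{t\le1}s^*(t)=0$, this forces $\varphi$ to be affine, contrary to Lemma~\ref{lem:rough}.

So $s^*\ge c$ on $(0,1]$. Then, by~\eqref{eq:unit}, for each $t\le1$ the scales $t\ell_k$ are eventually $(2/c)$-regular. For a uniform point of $[0,1]$, consider the slopes of $\varphi$ on the successive dyadic intervals containing it, minus $D_1(0)$. They form a martingale which is bounded in $L^1$ by $A$, and which therefore converges. Hence the rescaled shapes $\varphi(t\,\cdot)/(ts^*(t))$ become affine on each finite dyadic grid, in probability, as $t\to0$. These are limit shapes along $(2/c)$-regular scales, so this again contradicts Lemma~\ref{lem:rough}.
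\end{proof}

\subsection{Concatenating independent pieces}

We work at a scale $r$, with the units $r$ and $h(r)$. Consider a line on two consecutive unit blocks. A \emph{right connector} of order $y$ is a stable path within $y$ of the affine function with values $2y,-8y,-18y$ at the three endpoints. Let $Y^+$ be the least $y\ge1$ such that, given the view on the first block, a right connector of each order $y'\ge y$ has conditional $\PP$-probability at least $0.9$.

Define \emph{left connectors} with the values $-18y,-8y,2y$, and define $Y^-$ in the same way, given the view on the second block. By~\eqref{eq:cross} and Markov's inequality, $Y^\pm$ have exponential tails under $\PP$, uniformly in $r$.

Take $t_0$ and $K$ from Lemma~\ref{lem:turn} for a large $A$. Note that $s^*(t_0)>0$, and let $r=t_0\ell_k$. Under $\mu$, let $Y$ be the maximum of $\lceil G_0/h(r)\rceil$, of $Y^-$ for the view from $\Lambda_0$, and of $Y^+$ for the view from $\Lambda_{Kr}$.

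By~\eqref{eq:means}, the mean of $Y$ is bounded independently of $A$. So is the mean difference between the slope of a frame and that of the corresponding chord of $\Gamma$. On the other hand, by~\eqref{eq:centred}, the positive part of $(D_{t_0}(Kt_0)-D_{t_0}(0))/s^*(t_0)$ has mean at least $A/2$. So, for $A$ large, the slope of $\Lambda_{Kr}$ exceeds that of $\Lambda_0$ by $26Y+2$ units with probability bounded below as $k\to\infty$. Along a subsequence, we may also require that $Y$ takes a fixed value $y$ and that $\Gamma$ stays at a bounded distance from $\Lambda_0$.

Each position of $\Lambda_{Kr}$ has conditional probability at most $1/(h(r)s(r))$, and only $Ch(r)s(r)$ positions relative to $\Lambda_0$ are involved. So, with probability bounded below, a positive fraction of these positions is suitable. By~\eqref{eq:transfer} this is also true under $\PP$, and by Fubini's theorem we can fix one position.

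We thus obtain the following event, called a \emph{piece}, whose $\PP$-probability is at least $c$. It depends on the view from a first line on $[0,K+1]$. A last line starts at abscissa $K$ in a prescribed bounded position, and its slope is larger by at least $26y+2$. The event requires that $Y^-\le y$ on the first block and $Y^+\le y$ on the last one. It also requires a stable path on $[0,K+1]$, at bounded distance from the first line, with the following properties:
\begin{itemize}
\item it is at or above the first line at $0$, and at most $y$ above it at $1$;
\item it is at most $y$ above the last line at $K$, and at or above it at $K+1$.
\end{itemize}
Such a path can be glued to connectors of order $y$ on both sides.

Place $m$ pieces in a row, with a free unit block between consecutive pieces and at both ends. The first line of each piece starts at the beginning of the preceding free block. Choose it so that the affine functions of the two connectors cross at the middle of this block, with the slope decreasing by $6y$. The gluing rule then applies to these two connectors, and the junction loses $26y$ in slope.

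The views of the pieces are independent. Given these views and the previous free blocks, the connectors on a free block both exist with probability at least $0.8$. So, with probability at least $c^m$, we obtain a stable path along which the slope increases by at least $m$. We start with slope $-m/2$ and call this path the \emph{chain}. It has length at most $Cm$, and its heights range over at most $Cm^2$.

Next we extend the chain. Let $e$ be the right end of the last piece, and let $z$ be a large integer. For $j\ge0$, use a stable path on $[e,e+2^{j+1}]$ within $w_j=(z+j)h(2^jr)/h(r)$ of an affine function. Choose this function to be $2w_j$ above the previous one at $e$, and $2w_j$ below it at $e+2^j$. For $j=0$, the previous function is that of the last right connector. The gluing rule applies, and step $j$ loses $4(z+j)s(2^jr)/s(r)$ in slope. Proceed symmetrically on the left.

By~\eqref{eq:cross}, these paths all exist except with probability $Ce^{-cz}$. They are independent of the pieces and of the inner free blocks, so conditioning on the chain multiplies this probability by at most $2$.

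Return to the units $\ell_k$ and $h(\ell_k)$, centre the chain at the origin, and lift it by $Cm^2$. For $T\in2^{\mathbb N}$, put
\[
\xi=C\sum_{j\ge0:\ 2^jt_0\le T}(z+j)\,s^*(2^jt_0).
\]
We have shown that if $\xi\le cm$, then for large $k$, given the chain, with probability at least $1-Ce^{-cz}$ there is a stable path $P$ such that
\begin{equation}\label{eq:chain}
P(x)>(cm-\xi)|x|\ \text{ on }[-T,T],\qquad P\le Cm^2\ \text{ on the chain}.
\end{equation}
The upper bound also holds at the two sites next to the chain.

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:anchor}]
We first show that $s^*(T)T^{0.02}$ is unbounded. Otherwise $\xi$ is bounded in $T$. For fixed large $z$ and $m$, \eqref{eq:chain} then gives a valley of depth $cT$ on $[-T,T]$, with probability bounded below in $T$. But~\eqref{eq:unit} and $s^*(T)\to0$ imply that $\limsup_ks^\sharp(2T\ell_k)/s(\ell_k)\to0$ as $T\to\infty$. This contradicts Lemma~\ref{lem:valley}(b).

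Take a large $T_0$ at which $s^*(T)T^{0.02}$ reaches a new maximum, and let $T$ maximize $s^*(T)T^{-0.92}$ over $T\ge T_0$. By~\eqref{eq:unit}, the scale $\ell=T\ell_k$ is $2$-regular for large $k$, and $T^{-0.02}\le s^*(T)\le T^{0.91}$.

Fix $z$ such that $Ce^{-cz}\le\delta/2$, and let $m=\lceil T^{0.03}s^*(T)\rceil$. As $T_0\to\infty$,
\[
\xi\le Cz(\log T)^2\,T^{0.02}s^*(T)\ll m,\qquad s^*(T)\ll m\ll T,\qquad m^2\ll Ts^*(T).
\]
So for a fixed large $T_0$ and all large $k$, the path in~\eqref{eq:chain} has the required shape, with $[-a,a]$ the interval of the chain.

Let $\mathcal A$ be the event that such a path has conditional probability at least $1-\delta$, given the view from $\Lambda$ on $[-a,a]$. It only depends on the entries above $\Lambda$, since the path lies there. By Markov's inequality, $\PP(\mathcal A)\ge c^m/2$, and $m$ does not depend on $k$.
\end{proof}

\section{All the limit states have the same configuration law}\label{sec:resample}

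\begin{proposition}\label{prop:unique}
The law of $S$ is the same under all the limit states, and it is ergodic.
\end{proposition}

\subsection{The resampling}

Fix $\eps\in(0,1)$ and a local function $f$ of the configuration, with values in $[0,1]$. Write $\bar f_J$ for the average of the translates of $f$ supported in $J$. We choose a large $H$, then a small $\delta$, then a large scale $\ell$ given by Proposition~\ref{prop:anchor}.

Let $B_0,A_1,B_1,\dots,A_4,B_4$ be consecutive intervals, with $B_1=[0,n]$. Each $B_j$ has $n+1$ sites, and each $A_j$ has $2a+1$ sites and centre $x_j$. Their union $Z$ is contained in $(-\ell,\ell)$. Put $I=[-4\ell,4\ell]$.

Let $\omega=(S,\tau)$ be recurrent on $V\supset I$. The \emph{floor} $\Phi$ is the line on $I$ which has the slope of the frame $\Lambda_{-4\ell}$ and starts $5Hh$ below it. The \emph{level} of a position is its height above $\Phi$ divided by $Hh$.

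Let $\tau'$ be obtained by resampling the entries above $\Phi$ on $Z$. Add the particles $\chi=F\sum_j\delta_{x_j}$. Let $\Gamma'$ be the minimal path on $V$ for $(S+\chi,\tau')$, and let $\omega'$ be the corresponding recurrent state.

Let $\Lambda$ be the line of $(S,\tau')$ on $Z$ which is parallel to $\Phi$ at level $2$. Adding $\chi$ increases its flux by $F$ at each $x_j$, as in Proposition~\ref{prop:anchor}. Finally, let $\tau''$ be obtained from $\tau'$ by resampling once more the entries above $\Lambda$ on the $A_j$. Say that $\tau''$ is \emph{calm} if the following holds in $(S,\tau'')$.
\begin{enumerate}[(i)]
\item The lines used in this section are within $\eta h/10$ of the corresponding affine functions.
\item On $[-4\ell,0]$ and on $[0,4\ell]$, there are stable paths with level within $0.1$ of $3+3|x|/(4\ell)$.
\item There is no valley of depth $Hh$ under $\Lambda$, nor under the line at level $-19$ on $I$.
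\item After adding $F$ particles at $x_j$, no stable path on $[x_j-n,x_j+n]$ has level at least $-20$ at its ends and at most $3$ at $x_j$.
\item Consider the line which starts $\eta h/4$ below $\Lambda$ at the left end of $A_j$ and reaches level $-21$ after $\sqrt\delta\,\ell$ sites, and its mirror image about $x_j$. There is no valley of depth $\eta h/2$ under either of them.
\end{enumerate}

If the view from $\Phi$ has law $\PP$, these conditions hold with probability as close to $1$ as we wish. For (ii) and (iii), take $H$ large and use~\eqref{eq:cross} and Lemma~\ref{lem:valley}(b). A path as in (iv) is, for the configuration with the added particles, a valley of depth at least $Fn/2-24Hh$. So (iv) is likely for small $\delta$. For (v), use Lemma~\ref{lem:valley}(b) at a scale of order $\sqrt\delta\,\ell$, where valleys have depth $O(\delta^{0.49}h)$.

Say that $(\omega,\Phi)$ is \emph{good} if:
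\begin{itemize}
\item the level of $\Gamma$ is in $[4.9,5.1]$ on $I$;
\item in $\omega$ there are stable paths $\Theta^\pm$ on $I$ with level within $0.1$ of $-6\pm3x/\ell$;
\item given $(\omega,\Phi)$, the stacks $\tau''$ are calm except with probability $c_2^2\eps/100$.
\end{itemize}
By Lemma~\ref{lem:valley}(a) and~\eqref{eq:transfer}, the parameters can be chosen so that, under every limit state, the pair is good with probability at least $1-\eps$.

We now define the event of \emph{success}. First, we require that $\tau''$ is calm. Second, we require that the event $\mathcal A$ of Proposition~\ref{prop:anchor} occurs on each $A_j$, with a corresponding path $P_j$ on $B_{j-1}\cup A_j\cup B_j$.

Third, on each of $B_1$ and $B_3$, consider the lowest stable paths $W_\pm$ above $\Phi$ with ends on the lines $\Lambda\pm2\eta h$. We require that they have a common point. Join the leftmost common points in $B_1$ and $B_3$ by the lowest stable path $U$ above $\Phi$, and let $X$ be the value of $\bar f_{B_2}$ in the configuration of $U$.

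These objects only depend on the resampled entries, so their law does not depend on $(\omega,\Phi)$. For large $H$, the paths of Proposition~\ref{prop:meet} stay above $\Phi$ with high probability. So, given the four events $\mathcal A$, the common points exist with probability at least $c_2^2/2$. There is thus a number $q$, depending only on $f$ and on the parameters, such that they exist and $|X-q|\le\eps$ with conditional probability at least $c_2^2\eps/4$. Our last requirement is $|X-q|\le\eps$.

The stacks $\tau''$ are independent of the four events $\mathcal A$. Hence, for a good pair and small $\delta$, success has probability at least
\begin{equation}\label{eq:success}
c_\delta^4\big(c_2^2\eps/4-4\delta-c_2^2\eps/100\big)>0.
\end{equation}

\subsection{The new path}

For a recurrent state and $N\ge1$, let $\kappa_N$ be the least $k$ such that the minimal path on $[0,N+1]$ with ends $k$ and $0$ is positive at $N$. Moving the right end further away does not change this definition. The sequence $\kappa_N$ is non-decreasing, with limit $\kappa_\infty\le\infty$. Let $\kappa^*<\infty$ be the least $k$ such that the minimal path on $[0,\ell+1]$ with ends $k$ and $0$ has height at least $30Hh$ at $\ell$. For $N>4\ell$, define the local event
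\[
\mathcal K_N=\{\eta h/2<\kappa_N\le\kappa^*\}.
\]

\begin{lemma}\label{lem:new}
Assume that the pair is good and that the resampling succeeds.
\begin{enumerate}[(a)]
\item The path $\Gamma'$ has level at least $-20$ on $I$ and at most $4$ at $\ell$. It is at or below $\Gamma$ outside $Z$, and at most $\delta h$ above $\Lambda$ on the $A_j$ and at their neighbours. This remains true if $\chi$ is replaced by any $\chi'$ with $0\le\chi'\le\chi$.
\item In $\omega'$, we have $|\bar f_{B_2}-q|\le\eps$.
\item If $\Gamma'(N)=\Gamma(N)$, then $\omega$ and $\omega'$ agree on the right of $N$. Otherwise $\omega'\in\mathcal K_N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) From left to right, glue the part of $\Gamma$ on the left of $Z$, the first path in (ii) up to the end of $B_0$, the paths $P_1,\dots,P_4$, the second path in (ii) from the beginning of $B_4$, and the part of $\Gamma$ on the right of $Z$. The gluing rule applies, since $P_j$ is within $\delta h$ of $\Lambda$ next to $A_j$ and is more than $Fn\ge4Hh$ above it at its ends. The result is stable for $(S+\chi,\tau')$, which gives the upper bounds.

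Suppose that $\Gamma'(-4\ell)\le\Theta^+(-4\ell)$. The path $\min(\Gamma',\Theta^+,\Gamma)$, where $\Theta^+$ is ignored outside $I$, is below $\Phi$ on $Z$. It therefore only uses entries common to $\tau$ and $\tau'$, and it is stable in $\omega$. It is strictly below $\Gamma$ at $-4\ell$, which is impossible. The same argument applies at $4\ell$ with $\Theta^-$. So $\Gamma'$ has level at least $-18.1$ at both ends of $I$, and (iii) gives the lower bound.

(b) A path which stays at or below $\Lambda$ on the $A_j$ only uses entries common to $\tau'$ and $\tau''$. By (iv), the path $\Gamma'$ must then be above $\Lambda$ somewhere in each $A_j$. If it were more than $\eta h$ below $\Lambda$ at a neighbour of $A_j$, its excursion under one of the lines in (v) would be a forbidden valley. So $\Gamma'$ is within $\eta h$ of $\Lambda$ at the ends of $B_1$ and $B_3$. By (iii), it stays above $\Phi$ from $B_1$ to $B_3$.

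It follows that $W_-\le\Gamma'\le W_+$ on $B_1$ and on $B_3$. Hence $\Gamma'$ passes through the two common points, and it coincides with $U$ between them.

(c) The first claim holds because both paths are minimal on the right of $N$, where the stacks are unchanged.

Raise $\Gamma'(0)$ by $k$, and let $u$ be the minimal path on the right of $0$ with this starting point. If $k\le\eta h/2$, then $u$ is below the stable path which follows $W_+$ up to the common point in $B_1$ and then follows $\Gamma'$. So $\kappa_N>\eta h/2$. If $k=\kappa^*$, then $u(\ell)\ge\Gamma(\ell)$ by (a), so $u(N)\ge\Gamma(N)$. When $\Gamma(N)>\Gamma'(N)$, this gives $\kappa_N\le\kappa^*$.
\end{proof}

\subsection{The cost of the resampling}

\begin{lemma}\label{lem:cost}
There is $c_3>0$, independent of $\ell$ and $V$, such that the following holds for each choice of added particles $0\le\chi'\le\chi$. Let $\mathcal G$ and $\mathcal G'$ be events such that $\omega'\in\mathcal G'$ whenever $\omega\in\mathcal G$, the pair is good and the resampling succeeds. Then
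\[
c_3\,Q_V(\mathcal G,\ \text{the pair is good})\le Q_V(\mathcal G').
\]
\end{lemma}

\begin{proof}
Let $\mathcal F$ be the set of states which are recurrent on both components of $V\setminus I$ and whose zero path is a line on $I$. Given $\omega\in\Rec_V$ and any line $\Phi$ on $I$, extend $\Phi$ by minimal paths on these components. The map $(\omega,\Phi)\mapsto T_\Phi\omega$ is a bijection onto $\mathcal F$. It sends the product of $\bM$ and of the counting measure on lines to $\bM$.

Under $\bM$ restricted to $\mathcal F$, the entries above $0$ on $Z$ are fresh, so the resampling preserves this measure. Adding $\chi'$ also preserves $\bM$. As before, $\mathcal F+\chi'$ is in measure-preserving bijection with the pairs $(\omega',\Phi)$, where $\Phi$ is now a guide with the modified flux.

Given $\omega$, each possible floor has probability at most $1/(hs)$. By~\eqref{eq:success}, the pairs $(\omega',\Phi)$ produced by a success from a good pair with $\omega\in\mathcal G$ have measure at least
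\[
c\,hs\,\bM(\Rec_V)\,Q_V(\mathcal G,\ \text{good}).
\]
It remains to count these pairs for a given $\omega'$. By Lemma~\ref{lem:new}(a), the level of $\Gamma'$ is in $[-20,6]$ at $-4\ell$ and at $-3\ell$. So there are at most $27Hh$ possible starting corners for $\Phi$. By (i), increasing the slope of $\Phi$ by $30Hs$ raises it by more than $29Hh$ at $-3\ell$. So there are at most $30Hs$ possible slopes for each corner. The above measure is therefore at most $CH^2hs\,\bM(\Rec_V)\,Q_V(\mathcal G')$.
\end{proof}

Averaging over translations, we obtain, for local events $\mathcal G,\mathcal G'$ and every limit state $\mu$,
\begin{equation}\label{eq:cost}
c_3\big(\mu(\mathcal G)-\eps\big)\le\mu(\mathcal G').
\end{equation}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Let $\mu$ be a limit state and put $f^*=\mu[f\mid\mathcal I]$. By Lemma~\ref{lem:new}, we can apply~\eqref{eq:cost} with
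\[
\mathcal G=\big\{|\bar f_{(N,2N]}-q|>4\eps\big\},\qquad
\mathcal G'=\big\{|\bar f_{B_2}-\bar f_{(N,2N]}|>3\eps\big\}\cup\mathcal K_N.
\]
Letting $N\to\infty$, we get
\[
c_3\big(\mu(|f^*-q|>5\eps)-\eps\big)\le\mu\big(|\bar f_{B_2}-f^*|>\eps\big)+\mu\big(\eta h/2<\kappa_\infty<\infty\big).
\]
As $\ell\to\infty$, the first term on the right tends to $0$ by the ergodic theorem, and the second one tends to $0$ because $h\to\infty$. Hence $\mu(|f^*-q|>5\eps)\le2\eps$ for all large $\ell$ in our sequence.

The number $q$ depends on $\ell$ but not on $\mu$. Since $\eps$ is arbitrary, $f^*$ is almost surely equal to a constant, which is the same for any two limit states. This holds for every local function $f$, which proves the proposition.
\end{proof}

We denote this common law by $\pi$. Taking $J_k=V_k$ and using Theorem~\ref{thm:known}, we see that its density is $\zeta_c$.

\section{Proof of Theorem~\ref{thm:limit}: removing the average}\label{sec:pointwise}

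\subsection{Avalanches from the boundary}

\begin{lemma}\label{lem:boundary}
Let $b\ge d\ge2$. Under $\pi_{[1,b]}$, the avalanche started at $1$ causes a jump at $d$ with probability at most $C(\log d)^{-10}$.
\end{lemma}

\begin{proof}
Let $r_1\ge(\log d)^{10}$ be the first scale at which $s(r)r^{0.02}$ reaches a new maximum, and let $\ell$ maximize $s(r)r^{-0.92}$ over $r\ge r_1$. Then $\ell$ is $2$-regular. Since $1\le s(r)\le Cr^{0.9}$, it is at most a power of $\log d$.

For large $d$, with probability at least $1-1/d$, at least $c_1d/2$ of the blocks $[x,x+n]\subset[1,d]$ are hard. Indeed, otherwise Lemma~\ref{lem:Q}(d) shows that conditioning on the complement produces samples of length $d$, which contradict Lemma~\ref{lem:hard}.

Given the configuration, each hard block has probability at least $c_1/2$ to carry no stable path $u>0$ with height at most $c_1h/2$ at its midpoint. These events are independent for disjoint blocks. By Chebyshev's inequality, at least $cd$ of them occur, except with probability $Cn/d$.

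Let $u$ count the jumps of the avalanche. If $u(d)>0$, then $u>0$ on $[1,d]$, so outside the exceptional events $\sum_{x\le d}u(x)\ge cdh$. By stationarity and Wald's identity, the mean of $u$ is the Green function of the walk started at $1$ and killed outside $[1,b]$, which is at most $2$. Markov's inequality concludes the proof, since $h\ge(\log d)^{10}$.
\end{proof}

\subsection{Moving the boundary}

\begin{lemma}\label{lem:shift}
Let $b>d$ and $1\le w\le(\log d)^2$. The marginals of $\pi_{[1,b]}$ and $\pi_{[1-w,b]}$ on $(d,b]$ are at total variation distance at most $C/\log d$.
\end{lemma}

\begin{proof}
Take independent states with laws $Q_{[1-w,-1]}$ and $Q_{[1,b]}$, and an independent stack with law $\bP$ at $0$. For $k\in\Z$, set $u(0)=k$ and take the minimal paths on both sides. Let $Z(k)$ be $\sigma_0(k)$ plus the net number of particles which have left $0$. Put
\[
\varrho(k)=\Big(Z(k)-\max_{i<k}Z(i)\Big)^+.
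\]
Let $E$ be an event depending on the configuration on $(d,b]$, and let $E_k$ be the event that it occurs at step $k$. By Lemma~\ref{lem:Q}(b), the sequence $(\varrho(k),\mathbf 1_{E_k})$ is stationary.

The state with $S(0)=j$ is recurrent on $[1-w,b]$ if and only if $\max_{i<0}Z(i)<j\le Z(0)$. This happens for $\varrho(0)$ values of $j$. With Lemma~\ref{lem:Q}(a), we get
\[
\pi_{[1-w,b]}(E)=\frac{\mathrm E[\varrho(0)\mathbf 1_{E_0}]}{\bar\varrho},\qquad
\bar\varrho=\mathrm E\varrho(0)=\frac{b+w+1}{2w(b+1)}\ge\frac1{2w}.
\]

Let $r=\lceil(\log d)^3\rceil$ and $\Sigma=\sum_{k=1}^{r^2}\varrho(k)$. Then $\Sigma\le\max_{0\le k\le r^2}(Z(k)-Z(0))$. To bound this maximum, let each particle sent from $0$ walk until it returns to $0$, finds an empty site, or reaches $-w$ or $r$. These moves are legal, and the remaining moves can only bring more particles back to $0$. So $\Sigma$ is stochastically dominated by $1+w+r$ plus a binomial variable with parameters $r^2$ and $1/(2w)+1/(2r)$. Since $\mathrm E\Sigma=r^2\bar\varrho\ge r^2/(2w)$, we deduce that $\mathrm E|\Sigma-\mathrm E\Sigma|\le Cr$.

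By Lemma~\ref{lem:boundary}, the events $E_0,\dots,E_{r^2}$ coincide except with probability $Cr^2(\log d)^{-10}$. Averaging the above formula over $1\le k\le r^2$ gives
\[
\big|\pi_{[1-w,b]}(E)-\pi_{[1,b]}(E)\big|\le\frac{Cw}r+\frac{Cr^2}{(\log d)^{10}}\le\frac C{\log d}.\qedhere
\]
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Only the component of the origin matters, so let $V=[-a,b]$, with $d=\lfloor\min(a,b)/2\rfloor\to\infty$. For $0\le x\le(\log d)^2$, both $V$ and $V-x$ are obtained from their intersection by adding $x$ sites at one end. By Lemma~\ref{lem:shift} and its mirror image, the law of the configuration near $0$ under $\pi_V$ is within $o(1)$ of its law near a uniform site of $J=[0,(\log d)^2]$. The pairs $(J,V)$ are allowed in the definition of limit states. By Proposition~\ref{prop:unique}, every subsequential limit of $\pi_V$ is therefore equal to $\pi$.
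\end{proof}

\section{Proof of Theorem~\ref{thm:aval}: avalanches are finite}\label{sec:finite}

Take $J_k=V_k$, along a subsequence which defines a limit state $\mu$. Remove a particle at the origin, and let $-v\le0$ be the resulting minimal path. By Lemma~\ref{lem:Q}(b), $v$ has the law of the number of jumps in the avalanche started at the origin. We show that its support is tight under $\bar Q_k$. We use the resampling of Section~\ref{sec:resample}, with any function $f$.

\subsection{The number of jumps at the origin is tight}

Assume that it is not. Translating, we remove the particle at $x_1$. Along a subsequence, $v(x_1)$ then tends to infinity on events of probability at least $3\eps$, for some $\eps>0$.

Since $S_{-v}\ge0$, we have $v(x+1)\ge|R_x(-v(x))|-1$, and symmetrically on the left. So $v$ diverges at every fixed site on these events, in probability. For fixed $\ell$ and large $k$, the event $\mathcal G$ that $-v$ has height at most $-60Hh$ on all of $I$ thus has probability at least $5\eps/2$.

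For $0\le i\le F$, perform the resampling with $\chi'=i\delta_{x_1}$, starting from a good pair with $\omega\in\mathcal G$, and assume success. By Lemma~\ref{lem:new}(a) for $\chi'$ and for $0$, removing $i$ particles at $x_1$ from $\omega'$ lowers the height at $x_1$ by at most $23Hh$. The path $-v$ is below $\Phi$ on $Z$, so it is still stable after the resampling. Hence removing $i+1$ particles lowers this height by more than $30Hh$.

So $\omega'$ belongs to the event $\mathcal G_i'$ that $i$ is the largest number of particles whose removal at $x_1$ lowers the height there by at most $30Hh$. These events are disjoint. Lemma~\ref{lem:cost}, averaged over translations, gives $(F+1)c_3\eps\le1$. This is false for large $\ell$, by Lemma~\ref{lem:diverge}.

\subsection{The extent is tight}

Fix $j\ge1$, and let $\mathcal R_N$ be the event that the minimal path on $[0,N+1]$ with ends $-j$ and $0$ is negative at $N$. These events decrease with $N$.

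Let $\mathcal G$ be the event $\mathcal R_{N-\ell}$ translated to $\ell$, where $h\ge j$. After a success, $\Gamma'(\ell)\le\Gamma(\ell)-j$ by Lemma~\ref{lem:new}(a). On $\mathcal G$, this gives $\Gamma'(N)<\Gamma(N)$, so $\omega'\in\mathcal K_N$. By~\eqref{eq:cost},
\[
c_3\Big(\lim_N\mu(\mathcal R_N)-\eps\Big)\le\mu\big(\eta h/2<\kappa_\infty<\infty\big).
\]
Letting $\ell\to\infty$ and then $\eps\to0$, we obtain $\mu(\mathcal R_N)\to0$.

If $v(0)\le j$ and $v(N)>0$, then $\mathcal R_N$ occurs. Since $v(0)$ is tight and $\bar Q_k$ is invariant under reflection, the support of $v$ is tight.

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:aval}]
The probability that the avalanche started at $0$ stays in $[-N,N]$ is the mean of a local function of the initial configuration. By the tightness just proved, under $\pi$ this probability tends to $1$ as $N\to\infty$. So the avalanche is almost surely finite.

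By Theorem~\ref{thm:limit}, configurations with laws $\pi_{V_n}$ and $\pi$ can be coupled to agree on $[-N,N]$ with probability tending to $1$. With the same instructions, their avalanches then coincide with probability tending to $1$. The invariance of $\pi_{V_n}$ under the addition of a particle therefore passes to $\pi$. So does the lower bound $1/m$ of \cite[Theorem 3]{HJJM}.
\end{proof}

\end{document}
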